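\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{problem}[definition]{Problem}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\D{\mathcal{D}}
\def\G{\mathcal{G}}
\def\CC{\mathcal{C}}
\def\BB{\mathcal{B}}
\def\HH{\mathcal{H}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\def\R{\mathbf{R}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\HMF{\mathrm{HMF}}
\def\Sym{\mathrm{Sym}}
\def\sVec{\mathrm{sVec}}
\def\ev{\mathrm{ev}}
\DeclareMathOperator{\coker}{coker}

\title{Kazama-Suzuki fusion category and matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The Neveu-Schwarz fusion category of an $N=2$ minimal model is known to be
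equivalent to a category of graded matrix factorizations of $x^d-y^d$.
We prove this Landau-Ginzburg/conformal field theory correspondence for all
Kazama-Suzuki models $SU(k+1)_\ell/U(k)$.
The factorizations are obtained by twisting the bubbles of colored
Khovanov-Rozansky homology by a root of unity.
We also determine their morphisms of every degree in terms of chiral primary fields.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Y. Kazama and H. Suzuki obtained a large family of rational $N=2$
superconformal field theories from cosets \cite{KS}.
W. Lerche, C. Vafa and N. Warner \cite{LVW} and D. Gepner \cite{Gep2} observed
that the model $SU(k+1)_\ell/U(k)$ should be the infrared limit of a
Landau-Ginzburg model. Its potential is the power sum
\[
W=x_1^d+\dots+x_k^d,\qquad d=k+\ell+1,
\]
written in the elementary symmetric functions $e_1,\dots,e_k$.
A prediction of this kind is called a Landau-Ginzburg/conformal field theory
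correspondence.

The correspondence has a consequence which can be stated precisely, namely that
the two sides have the same topological defects.
On the Landau-Ginzburg side, a defect is a graded matrix factorization of
$W(e)-W(e')$, and fusion is the tensor product \cite{BR,CR}.
We denote the homotopy category of these factorizations by $\D$.
On the conformal side, the rational defects in the Neveu-Schwarz sector form a
fusion category $\K=\K(k,\ell)$, which is built from the quantum groups of
$\mathfrak{sl}_{k+1}$ and $\mathfrak{sl}_k$ at $q=e^{\pi i/d}$.

\begin{problem}\label{problem}
Is $\K(k,\ell)$ tensor equivalent to a full subcategory of $\D$?
\end{problem}

\subsection{Minimal models and colored planar diagrams}

The case $k=1$ is the minimal model with potential $x^d$.
I. Brunner and D. Roggenkamp matched the fusion rules in this case \cite{BR}.
A. Davydov, A. Ros Camacho and I. Runkel proved the tensor equivalence for odd
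$d$ \cite{DRR}, and A. Ros Camacho and T. Wasserman proved it for all $d$
\cite{RW}.
For $k=2$, N. Behr and S. Fredenhagen constructed factorizations for a family of
rational defects and boundary conditions, and recovered a part of the fusion
rules \cite{BF1,BF2}.
As far as we know, Problem \ref{problem} has remained open for all
Kazama-Suzuki models beyond the minimal ones.
Their central charges $3k\ell/d$ are unbounded, whereas a minimal model has
central charge less than $3$.

The same potential occurs in knot theory.
Extending the work of M. Khovanov and L. Rozansky \cite{KR}, Y. Yonezawa
\cite{Yon} and H. Wu \cite{Wu} attached it to a $k$-colored edge of a planar
diagram for $\mathfrak{sl}_{d-1}$.
We take three ideas from \cite{Yon}.
An edge can split and merge along a decomposition of its alphabet.
A higher color can be studied inside a bundle of $1$-colored edges.
An edge of color $d$ is contractible, because the potential then becomes one of
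the Koszul equations.

\subsection{Result I: Twisted bubbles and tensor equivalence}

Split a $1$-colored edge off a $k$-colored edge and merge it back.
This bubble is a direct sum of $k$ shifted lines \cite[Section 4.4]{Yon}.
Now multiply the variable of the $1$-colored edge by a primitive $d$-th root of
unity before merging. The potential does not change, and we get a new
factorization $\overline B$.
For $k=2$ this is the basic defect of Behr and Fredenhagen.
Performing the same operation on the alphabet $\{x_1,\dots,x_k,0\}$ gives a
second factorization $\overline A$. We denote the unit of $\D$ by $I$.

\begin{theorem}[Corollary \ref{main1} in Section \ref{sec6.3}]
For all $k,\ell\geq1$, there is a fully faithful $\C$-linear monoidal functor
\[
\Phi:\K(k,\ell)\longrightarrow\D .
\]
Its image is generated by $\overline A$, $\overline B$ and $I\langle1\rangle$
under tensor products, direct sums and direct summands.
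\end{theorem}

This answers Problem \ref{problem}.
In particular, the simple objects of $\K$ give indecomposable and pairwise
non-isomorphic factorizations, whose fusion rules and associators are those of
the conformal field theory.
We take the standard coset description as the definition of $\K$, see Section
\ref{sec3.2}. No statement about vertex algebras is used or proved.

\subsection{Result II: Morphisms and chiral primary fields}

The chiral primary fields are simple objects $P_\lambda$ of $\K$, indexed by
the partitions $\lambda$ in the rectangle $\rho=(\ell^k)$.
Conformal field theory predicts that the chiral operators between two defects
are indexed by a left-moving and a right-moving chiral primary.
We prove this too.

\begin{theorem}[Theorem \ref{main2} in Section \ref{sec6.3}]
For objects $X,Y$ of $\K$ and $j\in\Z$, the morphisms of degree $j$ are given by
\[
\Hom^j_{\D}(\Phi X,\Phi Y)\simeq
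\bigoplus_{\substack{\lambda,\mu\subset\rho\\|\lambda|+|\mu|=j}}
\Hom_{\K}(X,Y\otimes P_\lambda\otimes P_\mu^*).
\]
\end{theorem}

Full faithfulness is the case $j=0$.
For $k=1$ the simple factorizations have rank one and their morphisms can be
written down. In general we argue indirectly.
We first embed the right-hand side as a direct summand.
There are maps $\overline A\to\overline B$ and $\overline B\to\overline A$, both
of degree one, whose cones are shifts of $I$.
By induction on the objects, both maps act invertibly on the complementary
summand. Since that summand is graded and finite-dimensional, it is zero.

\subsection{Organization of paper}

Section \ref{sec2} fixes the category of factorizations, and Section \ref{sec3}
describes $\K$.
In Section \ref{sec4} we define the twisted bubbles and let the Hecke algebra
act on their tensor powers.
The functor $\Phi$ is constructed in Section \ref{sec5}, and both theorems are
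proved in Section \ref{sec6}.
Three proofs are postponed to Section \ref{sec7}.

\section{$\Z$-graded matrix factorization and bimodule}\label{sec2}

Throughout, $k,\ell\geq1$, $d=k+\ell+1$, $q=e^{\pi i/d}$ and $\eta=q^{-2}$.
Categories and functors are $\C$-linear.

\subsection{Power sum potential}\label{sec2.1}

Let $S=\C[e_1,\dots,e_k]$ be the ring of symmetric polynomials in
$x_1,\dots,x_k$, where $\deg x_i=2$.
We write $p_j$ for the power sums and $h_j$ for the complete symmetric
functions, so that $W=p_d$.
In $S\otimes_\C S$, the second copy of $s\in S$ is written $s'$.

Let $\D=\HMF^{gr}_{S\otimes S,W-W'}$ be the homotopy category of
\cite[Section 2]{Yon}, taken over $\C$.
An object is a $\Z_2\oplus\Z$-graded free module with an odd map of degree $d$
whose square is $W-W'$. It is required to be homotopy equivalent to an object
of finite rank.
Morphisms are even and of degree zero.
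The grading shift is $\{j\}$ and the parity change is $\langle1\rangle$.
We put $\Hom^j(M,N)=\Hom_\D(M\{j\},N)$.

The tensor product over the middle copy of $S$ makes $\D$ monoidal.
The unit $I$ is the factorization of a $k$-colored line, that is, the Koszul
factorization of the sequence $(e_j-e'_j)_{j=1}^k$.
The unit isomorphisms are induced by the projection $I\to S$ \cite{KR,CR}.
The object $I\langle1\rangle$ commutes naturally with all objects by the Koszul
sign rule.

The space $\bigoplus_j\Hom^j(M,N)$ is finite-dimensional.
We have $\Hom^j(I\langle1\rangle,I)=0$ for all $j$, and
$\bigoplus_j\Hom^j(I,I)$ is the Jacobian ring \cite{KR,Dyc}:
\begin{equation}\label{jacobi}
\bigoplus_j\Hom^j(I,I)=S/(h_{\ell+1},\dots,h_{\ell+k})
=H^*(\mathrm{Gr}(k,k+\ell);\C).
\end{equation}
It has dimension $\binom{k+\ell}{k}$, and $e_k^\ell$ is a nonzero class of top
degree.

\subsection{Factorization of a bimodule}

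Let $\BB$ be the monoidal category of graded $S$-bimodules $M$ which are free of
finite rank as left modules, and on which the left and right actions of $W$
agree. We put $\overline M=M\otimes_SI$.
The operations $M\otimes_S-$ are examples of the fusion functors of \cite{BF2}.

\begin{proposition}\label{bimod}
\begin{itemize}
\item[(1)] $M\mapsto\overline M$ is a monoidal functor $\BB\to\D$.
\item[(2)] An exact sequence $0\to M_1\to M_2\to M_3\to0$ with maps of degrees
$i$ and $j$ gives an exact triangle, with connecting morphism in
$\Hom^{d-i-j}(\overline M_3,\overline M_1\langle1\rangle)$.
Connecting morphisms are compatible with tensoring by an object of $\BB$ on
either side.
\item[(3)] If $M$ has finite projective dimension over $S\otimes S/(W-W')$, then
$\overline M$ is contractible.
\end{itemize}
\end{proposition}
\begin{proof}
(1) The module $\overline M$ is free of finite rank over $S\otimes S$, and its
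potential is $W-W'$.
The structure map $M\otimes I\otimes M'\otimes I\to M\otimes M'\otimes I$
projects the first $I$ to $S$.
It is obtained by applying $M\otimes_S-$ to the unit isomorphism of
$\overline{M'}$, so it is a homotopy equivalence.
It is associative because the projections of different copies of $I$ commute.

(2) The sequence splits as a sequence of left modules.
Hence the resulting sequence of factorizations splits over $S\otimes S$, and the
connecting morphism is the off-diagonal block of the differential.
The structure maps in (1) are chain maps which are natural in $M$ and $M'$, so
they commute with connecting morphisms.

(3) The factorization $\overline M$ is the folding of a free resolution of $M$
over $S\otimes S$, equipped with a square-zero homotopy for $W-W'$.
By \cite[Section 7]{Eis}, it is the periodic part of a free resolution of $M$
over the hypersurface ring. This part is contractible when the projective
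dimension is finite.
\end{proof}

\section{Kazama-Suzuki fusion category}\label{sec3}

\subsection{Quantum $\mathfrak{gl}_n$ and Hecke algebra}\label{sec3.1}

For $1\leq n<d$, let $\G_n$ be the category of tilting modules of
$U_q(\mathfrak{gl}_n)$ modulo negligible morphisms.
We use the following standard facts \cite{AP,Wen}.

The category $\G_n$ is a semisimple ribbon category.
Its simple objects $V_\lambda$ are indexed by the {\bf admissible} weights
\[
\lambda=(\lambda_1\geq\dots\geq\lambda_n)\in\Z^n,\qquad
\lambda_1-\lambda_n\leq d-n ,
\]
and it is graded by $|\lambda|=\sum\lambda_i$.
If $V$ is the vector representation, then $V\otimes V_\lambda$ is the sum of the
admissible $V_{\lambda+\epsilon_i}$.
The objects $D=V_{(1^n)}$ and $J=V_{(d-n,0,\dots,0)}$ are invertible, and
\begin{equation}\label{current}
D\otimes V_\lambda\simeq V_{\lambda+(1^n)},\qquad
J\otimes V_\lambda\simeq V_{(\lambda_n+d-n,\lambda_1,\dots,\lambda_{n-1})}.
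\end{equation}

Let $H_m$ be the Hecke algebra with generators $T_1,\dots,T_{m-1}$ and quadratic
relation $(T_r-1)(T_r+\eta)=0$.
It acts on $V^{\otimes m}$ by $q^{-1}$ times the braiding.
The $H_m$-module $\Hom_{\G_n}(V_\lambda,V^{\otimes m})$ is Wenzl's simple module.
It has a basis indexed by the standard tableaux of shape $\lambda$ whose
intermediate shapes are all admissible.
The action is given by the seminormal formulas, which do not involve $n$.
In particular, the Jucys-Murphy eigenvalues record the contents of the boxes
modulo $d$.

We put $y_m=\sum_w(-1)^{\mathrm{length}(w)}T_w\in H_m$.
For $m<d$, let $s_m$ be the idempotent of the character $T_r\mapsto1$.

\begin{lemma}\label{ideal}
The maps $H_m\to\End_{\G_n}(V^{\otimes m})$ are surjective.
Their kernels form the tensor ideal generated by $y_{n+1}$ and, if $n\geq2$, by
$s_{d-n+1}$.
\end{lemma}
\begin{proof}
The map $H_m\to\End_{U_q(\mathfrak{gl}_n)}(V^{\otimes m})$ is surjective
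\cite{DPS}, and its kernel is generated by $y_{n+1}$ \cite{Har}.
This settles the case $n=1$.

For $n\geq2$, call a dominant weight $\nu$ a wall weight if $\nu_1-\nu_n=d-n+1$.
Its Weyl module $V_\nu$ is simple, tilting and negligible.
The module $V_\lambda\otimes V$ has Weyl factors $V_{\lambda+\epsilon_i}$, and
the Jucys-Murphy element separates factors whose new boxes have different
contents modulo $d$.
For admissible $\lambda$, all these contents are different.
By induction, $V^{\otimes m}$ is a sum of admissible modules and of modules
$V_\nu\otimes V^{\otimes r}$ with $\nu$ a wall partition.
Hence the negligible morphisms are generated by the identities of these $V_\nu$.

For a wall weight $\nu$, only the boxes in rows $1$ and $n$ have congruent
contents. Thus, for $1<i<n$ and $\nu+\epsilon_i$ dominant, $V_{\nu+\epsilon_i}$
is a summand of $V_\nu\otimes V$.
Every wall partition is reached from $(d-n+1,0,\dots,0)$ by adding such boxes
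and full columns.
\end{proof}

\subsection{Definition of the category}\label{sec3.2}

Let $\mathcal S_n$ be the fusion category of $U_q(\mathfrak{sl}_n)$, which has
level $d-n$.
Let $\mathcal U$ be the pointed braided category with simple objects
$t\in\Z/k(k+1)d$ and quadratic form $q^{t^2/k(k+1)}$.
Let $\psi$ be the odd line in $\sVec$. The category $\sVec$ is the
Neveu-Schwarz part of $SO(2k)_1$.
In the product
\begin{equation}\label{product}
\mathcal S_{k+1}\boxtimes\mathcal S_k^{rev}\boxtimes\mathcal U^{rev}\boxtimes\sVec ,
\end{equation}
we write the simple objects as $(\Lambda;\lambda,t)$ and
$\psi\otimes(\Lambda;\lambda,t)$.

The identification current $\mathbb J=\psi\otimes(J;J,d)$ has order $k(k+1)$ and
trivial self-braiding. It acts freely on the simple objects, as one sees from
the charge $t$.
Its centralizer is given by the selection rule \cite{Gep1,LVW}
\begin{equation}\label{selection}
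t\equiv-k|\Lambda|+(k+1)|\lambda|\pmod{k(k+1)} .
\end{equation}

\begin{definition}
The category $\K=\K(k,\ell)$ is the braided fusion category of modules over the
commutative algebra $\bigoplus_{j\in\Z/k(k+1)}\mathbb J^j$ in the centralizer of
$\mathbb J$.
\end{definition}

Its simple objects are the $\mathbb J$-orbits of labels satisfying
(\ref{selection}). For $k=1$ it is the category studied in \cite{DRR}.

\subsection{Field identification}\label{sec3.3}

Let $\CC=\G_{k+1}\boxtimes\G_k^{rev}\boxtimes\sVec$.
We multiply its braiding $c_{X,Y}$ by $q^{-|X||Y|}$, where $|X|$ is the sum of
the degrees in the first two factors.
The simple objects of these factors are written $\sA_\lambda$ and $\sB_\lambda$,
and their vector representations are $\sA$ and $\sB$.
Their invertible objects from (\ref{current}) are $D_A,J_A$ and $D_B,J_B$.
Then
\begin{equation}\label{braiding}
c_{\sA,\sA}=T,\qquad c_{\sB,\sB}=\eta T^{-1},\qquad
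c_{\sB,\sA}\,c_{\sA,\sB}=\eta .
\end{equation}

\begin{lemma}\label{pi}
There is a braided functor $\pi:\CC\to\K$ with
\[
\sA\mapsto(V;1,-k),\qquad\sB\mapsto(1;V^*,-k-1),\qquad\psi\mapsto\psi .
\]
It is essentially surjective and sends simple objects to simple objects.
The simple objects sent to the unit form the free abelian group $\Gamma$ on
\[
\gamma_1=D_A^{-1}\otimes D_B,\qquad\gamma_2=\psi\otimes J_A^{-1}\otimes J_B .
\]
\end{lemma}
\begin{proof}
Restrict the first two factors to $\mathfrak{sl}_{k+1}$ and $\mathfrak{sl}_k$,
and apply charge conjugation to the second.
Give an object of bidegree $(a,b)$ the charge $t=-ka-(k+1)b$.
Compared with $\G_{k+1}\boxtimes\G_k^{rev}$, the braiding of (\ref{product})
acquires the power of $q$ with exponent
\[
-\frac{aa'}{k+1}+\frac{bb'}{k}-\frac{(ka+(k+1)b)(ka'+(k+1)b')}{k(k+1)}
=-(a+b)(a'+b').
\]
So the functor is braided. It sends simple objects to simple objects, and the
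labels which occur are exactly those satisfying (\ref{selection}).

In (\ref{product}), the object $\gamma_2$ goes to $\mathbb J^{-1}$.
The simple objects going to the unit there are the $D_A^a\otimes D_B^b$ with
$d\mid a+b$. They are generated by $\gamma_1$ and
$\gamma_2^{k(k+1)}=D_A^{-k\ell}\otimes D_B^{(k+1)(\ell+1)}$.
Finally, the bidegrees $(-k-1,k)$ and $(-\ell,\ell+1)$ of $\gamma_1$ and
$\gamma_2$ are linearly independent.
\end{proof}

We use the same symbol for an object of $\CC$ and for its image in $\K$.

\begin{definition}
Let $F$ be a monoidal functor from a braided category to $\BB$ or $\D$.
A homogeneous morphism $h:FY\to FY'$ is {\bf left natural} if, for all $X$,
\[
F(c_{Y',X})(h\otimes1)=(1\otimes h)F(c_{Y,X}).
\]
It is {\bf right natural} if $F(c_{X,Y'})(1\otimes h)=(h\otimes1)F(c_{X,Y})$ for
all $X$.
\end{definition}

Each of these two classes contains the morphisms $F(g)$, and is closed under
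composition, tensor products and inverses.
By the hexagon axioms, it is enough to test tensor generators $X$.

\begin{proposition}\label{descent}
Let $F:\CC\to\D$ be a monoidal functor. Suppose that there are left natural
isomorphisms of degree zero
\[
F(D_A)\simeq F(D_B),\qquad F(J_B)\simeq F(\psi\otimes J_A).
\]
Then $F\simeq\Phi\circ\pi$ for a monoidal functor $\Phi:\K\to\D$.
\end{proposition}
\begin{proof}
See Section \ref{sec7.1}.
\end{proof}

\section{Twisted bubbles and Hecke algebra}\label{sec4}

\subsection{Definition of twisted bubbles}

Put $f(z)=\prod_i(z-x_i)\in S[z]$. For a variable $a$ of degree $2$, put
\[
f^a(z)=f(z)+(1-\eta)\,a\,\frac{f(z)-f(a)}{z-a}.
\]
If $a$ is a root of $f$, then $f^a$ is obtained by replacing this root by
$\eta a$. If $a=0$, then $f^a=f$.

\begin{definition}
We define bimodules
\[
A=S[a]/(af(a))\,\{-k\},\qquad B=S[a]/(f(a))\,\{1-k\}.
\]
The left action is the obvious one. The right action sends the coefficients of
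$f$ to those of $f^a$.
\end{definition}

For a word $w=(w_1,\dots,w_m)$ in $A$ and $B$, the bimodule
$w_1\otimes\dots\otimes w_m$ is a quotient of $S[a_1,\dots,a_m]$.
We describe it by paths.
Start with the set $\{x_1,\dots,x_k\}$ in the field $\Omega=\C(x_1,\dots,x_k)$.
At step $r$, choose an element $a_r$ of the current set and replace it by
$\eta a_r$. If $w_r=A$, we may instead do nothing and put $a_r=0$.
The resulting sequence $(a_1,\dots,a_m)$ is a {\bf $w$-path}.

The tensor product is a tower of extensions by monic polynomials, which have
simple roots in $\Omega$.
Hence it is free as a left module, and a polynomial vanishes in it if and only
if it vanishes on all $w$-paths.
Evaluating on paths, we find that the right action is given by
\begin{equation}\label{right}
p'_j=p_j+(\eta^j-1)(a_1^j+\dots+a_m^j).
\end{equation}
Taking $j=d$ shows that $A$ and $B$ belong to $\BB$.

There are exact sequences of bimodules
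\begin{equation}\label{two}
0\to S\xrightarrow{\ \iota\ }A\xrightarrow{\ \phi^+}B\to0,\qquad
0\to B\xrightarrow{\ \phi^-}A\longrightarrow S\to0 .
\end{equation}
Here $\iota(1)=f(a)$, the map $\phi^+$ is the projection, $\phi^-$ is
multiplication by $a$, and the last map sets $a=0$.
The maps $\phi^\pm$ have degree $1$, and the other two have degree $k$.

\subsection{Crossings of twisted bubbles}

Let $T$ be the Demazure-Lusztig operator on polynomials in $a_1,a_2$,
\[
Tg=g-(a_2-\eta a_1)\frac{g-g^s}{a_2-a_1},\qquad g^s(a_1,a_2)=g(a_2,a_1).
\]
Its copies $T_r$ satisfy the relations of $H_m$ on $S[a_1,\dots,a_m]$ \cite{Lus}.
We have
\begin{equation}\label{DL}
Tg=\frac{(\eta-1)a_1g+(a_2-\eta a_1)g^s}{a_2-a_1},\qquad
\eta T^{-1}g=\frac{(\eta-1)a_2g+(a_2-\eta a_1)g^s}{a_2-a_1}.
\end{equation}

\begin{proposition}\label{crossing}
For $Y\in\{A,B\}$, the operator $T$ induces a bimodule map
$Y\otimes A\to A\otimes Y$, and $\eta T^{-1}$ induces a bimodule map
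$Y\otimes B\to B\otimes Y$.
\end{proposition}
\begin{proof}
Suppose that $g$ vanishes on the $(Y,A)$-paths, and let $(a_1,a_2)$ be an
$(A,Y)$-path.
If $a_2=\eta a_1$, then it is also a $(Y,A)$-path, and $Tg=g=0$ there.
Otherwise $a_1\neq a_2$, and $(a_2,a_1)$ is a $(Y,A)$-path.
So is $(a_1,a_2)$, except possibly when $a_1=0$, and in that case the
coefficient of $g$ in (\ref{DL}) is zero.
Hence $Tg$ vanishes on the $(A,Y)$-paths.

The argument for $\eta T^{-1}$ is the same, the exceptional case being $a_2=0$.
Both operators commute with symmetric polynomials in $a_1,a_2$.
By (\ref{right}), they commute with the right action.
\end{proof}

For words in $B$ alone, this Hecke action is a form of B. Elias's quantum Satake
functor \cite{Eli}.

Let $\HH$ be the additive idempotent completion of the braided category generated
by $\sA$ and $\sB$, subject to (\ref{braiding}) and the Hecke relation for $T$.
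We send $c_{Y,\sA}$ to $T$ and $c_{Y,\sB}$ to $\eta T^{-1}$.
Each colored braid relation then takes the form
\[
T_1^{e}T_2^{e}T_1^{e'}=T_2^{e'}T_1^{e}T_2^{e}\qquad(e,e'=\pm1),
\]
which holds in the braid group.
We thus obtain a monoidal functor $\HH\to\BB$ with $\sA\mapsto A$ and
$\sB\mapsto B$.

\begin{lemma}\label{natural}
The maps $\phi^+$ and $\iota$ are left natural, and $\phi^-$ is right natural.
The maps $(\phi^\pm)^{\otimes m}$ are $H_m$-linear.
\end{lemma}
\begin{proof}
The map $\phi^+$ is induced by the identity of the polynomial ring, so both
claims for it are clear.
From (\ref{DL}) we get $T(a_2g)=a_1\,\eta T^{-1}g$, which is the right naturality
of $\phi^-$.
The map $(\phi^-)^{\otimes m}$ is multiplication by the symmetric polynomial
$a_1\cdots a_m$.

For $\iota$, let $X\in\{A,B\}$ and $g\in\C[a]$.
We must show that the crossing $A\otimes X\to X\otimes A$ sends $f(a_1)g(a_2)$ to
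$g(a_1)f^{a_1}(a_2)$. Evaluate both polynomials on an $(X,A)$-path.
They are both $0$ if $a_2\neq0$. They are both $\eta f(0)g(a_1)$ if
$a_2=0\neq a_1$, and both $f(0)g(0)$ if $a_1=a_2=0$.
\end{proof}

\subsection{Exterior and symmetric powers}

For $Y\in\{A,B\}$ and $m<d$, we put
\[
\wedge^mY=y_mY^{\otimes m},\qquad\Sym^mY=s_mY^{\otimes m}.
\]
These are direct summands of $Y^{\otimes m}$.

\begin{proposition}\label{exterior}
\begin{itemize}
\item[(1)] $y_{k+2}$ acts by zero on $A^{\otimes(k+2)}$, and $y_{k+1}$ acts by
zero on $B^{\otimes(k+1)}$.
\item[(2)] $\wedge^{k+1}A$ and $\wedge^kB$ are invertible bimodules, and there is
a left natural isomorphism of degree zero between them.
\end{itemize}
\end{proposition}
\begin{proof}
Let $g$ be a polynomial in the image of $y_m$.
For every $r$, it is the product of $a_{r+1}-\eta a_r$ and a polynomial which is
symmetric in $a_r,a_{r+1}$.
It follows that $g$ is the product of
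\[
\Delta_m=\prod_{i<j}(a_j-\eta a_i)
\]
and a symmetric polynomial. For $m<d$, all such products occur.

(1) The polynomial $\Delta_m$ vanishes on every path which moves a root twice or
does nothing twice. For the lengths in the statement, every path is of this kind.

(2) The paths on which $\Delta_{k+1}$, respectively $\Delta_k$, does not vanish
are those moving every root exactly once.
On these paths, a symmetric polynomial in the $a_r$ is an element of $S$.
So both bimodules are free of rank one, with a generator of degree zero and with
right action $e'_j=\eta^je_j$. In particular they are invertible.

By (1), the map $(\phi^+)^{\otimes(k+1)}$ kills $\wedge^{k+1}A$.
By (\ref{two}), the restriction of $1\otimes(\phi^+)^{\otimes k}$ to
$\wedge^{k+1}A$ is therefore $(\iota\otimes1)v$ for a map
$v:\wedge^{k+1}A\to\wedge^kB$ of degree zero.
Evaluation on the path $(0,x_1,\dots,x_k)$ shows that $v\neq0$, so $v$ is an
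isomorphism.
It is left natural by Lemma \ref{natural}, because $\iota$ remains injective
after tensoring.
\end{proof}

The bimodule $\Sym^mY$ is the image of the polynomials which are symmetric in
$a_1,\dots,a_m$.
Its rank is therefore the number of multisets $\{a_1,\dots,a_m\}$ coming from
paths:
\begin{equation}\label{rank}
\operatorname{rank}\Sym^mA=\binom{m+k}{k},\qquad
\operatorname{rank}\Sym^mB=\binom{m+k-1}{k-1}.
\end{equation}

\begin{proposition}\label{symmetric}
For $1\leq m<d$, there is an exact sequence
\[
0\longrightarrow\Sym^{m-1}A\longrightarrow\Sym^mA\longrightarrow\Sym^mB
\longrightarrow0
\]
whose maps are left natural and have degrees $k$ and $m$.
\end{proposition}
\begin{proof}
The maps are $s_m(\iota\otimes1)$ and $(\phi^+)^{\otimes m}$, and the second is
surjective.
The kernel of $(\phi^+)^{\otimes m}$ on $A^{\otimes m}$ is the sum of the images
of $\iota$ inserted at the $m$ positions.
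By left naturality these insertions differ by products of the $T_r$, which $s_m$
absorbs. This gives exactness in the middle.
The first map is then injective by (\ref{rank}), since its source is free.
\end{proof}

The next proposition is the twisted counterpart of the contractibility of an
edge of color $k+(\ell+1)=d$ in \cite[Section 4.2]{Yon}.

\begin{proposition}\label{contractible}
The factorization $\overline{\Sym^{\ell+1}A}$ is contractible.
If $k\geq2$, so is $\overline{\Sym^{\ell+2}B}$.
\end{proposition}
\begin{proof}
See Section \ref{sec7.2}.
\end{proof}

\section{Tensor functor from the Kazama-Suzuki category}\label{sec5}

\begin{theorem}\label{functor}
There is a monoidal functor $\Phi:\K\to\D$ with $\Phi(\sA)=\overline A$,
$\Phi(\sB)=\overline B$ and $\Phi(\psi)=I\langle1\rangle$.
With respect to $\Phi$, the morphism $\phi^+$ is left natural and $\phi^-$ is
right natural.
\end{theorem}
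\begin{proof}
Consider the composite $F:\HH\to\BB\to\D$.
In $\HH$, changing a crossing between $\sA$ and $\sB$ only changes a scalar.
Hence every word is isomorphic to some $\sA^{\otimes a}\otimes\sB^{\otimes b}$,
whose endomorphisms are spanned by $H_a\otimes H_b$.
We apply Lemma \ref{ideal} for $n=k+1$ and $n=k$.
By Propositions \ref{exterior} (1) and \ref{contractible}, the functor $F$
factors through the full subcategory $\CC_+$ of $\CC$ generated by $\sA$ and
$\sB$ under tensor products, sums and summands.

Put $D=D_A\otimes D_B$.
Every object of $\G_{k+1}\boxtimes\G_k$ has the form $D^{-r}\otimes X$ with $X$
in $\CC_+$, and tensoring with $D$ is fully faithful.
The object $F(D)$ is invertible by Proposition \ref{exterior} (2).
So $F$ extends by $F(D^{-r}\otimes X)=F(D)^{-r}\otimes F(X)$, where the monoidal
structure moves $F(D)^{-1}$ past $F(X)$ by the mate of $F(c_{D,X})$.
We extend further to $\CC$ by $F(\psi\otimes X)=F(X)\langle1\rangle$, using the
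Koszul sign rule.
Naturality with respect to $X=\psi$ then holds for all morphisms of $\D$.

It remains to verify the hypotheses of Proposition \ref{descent}.
The first isomorphism is Proposition \ref{exterior} (2).
For the second, take $m=\ell+1$ in Proposition \ref{symmetric}.
The middle term becomes contractible, so the connecting morphism is an
isomorphism
\[
\delta:F(J_B)=\overline{\Sym^{\ell+1}B}\longrightarrow
\overline{\Sym^{\ell}A}\langle1\rangle=F(\psi\otimes J_A).
\]
Its degree is $d-k-(\ell+1)=0$.
For $X\in\{A,B\}$, the crossings identify the exact sequence tensored by $X$ on
the right with the exact sequence tensored by $X$ on the left.
By Proposition \ref{bimod} (2), the morphism $\delta$ is left natural.

Thus $F\simeq\Phi\circ\pi$.
The last claim follows from Lemma \ref{natural}, since $\pi$ is braided and
essentially surjective.
\end{proof}

\section{Morphisms and chiral primary fields}\label{sec6}

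\subsection{Algebra of morphisms}\label{sec6.1}

For $X,Y$ in $\K$, put $H(X,Y)=\bigoplus_j\Hom^j(\Phi X,\Phi Y)$.
The functor $H(-,1)$ is represented by the graded object
\[
\R=\bigoplus_{X\ \mathrm{simple}}H(X,1)\otimes X ,
\]
which has finite length. Let $\xi\in H(\R,1)$ be the universal element.
By rigidity, we have isomorphisms
\begin{equation}\label{represent}
\Hom_\K(X,Y\otimes\R)\simeq H(X,Y),\qquad g\mapsto(1\otimes\xi)\Phi(g).
\end{equation}
The element $\xi\otimes\xi$ makes $\R$ a graded algebra in $\K$.

Composition with $\phi^\pm$ is represented by morphisms of degree one,
\[
\phi^+_\R:\sA\otimes\R\to\sB\otimes\R,\qquad
\phi^-_\R:\sB\otimes\R\to\sA\otimes\R .
\]
They are given by left multiplication with the mates $\sB^*\otimes\sA\to\R$ and
$\sA^*\otimes\sB\to\R$ of $\phi^\pm$.
Let $Q\subset\R$ be the subalgebra generated by the images of these two mates.
A subobject $Z\subset\R$ is a left $Q$-submodule if and only if
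\[
\phi^+_\R(\sA\otimes Z)\subset\sB\otimes Z\quad\text{and}\quad
\phi^-_\R(\sB\otimes Z)\subset\sA\otimes Z .
\]

\subsection{Chiral primary fields}

Let $\rho=(\ell^k)$. A partition $\lambda\subset\rho$ is admissible for both
$\G_{k+1}$ and $\G_k$. We put
\[
P_\lambda=P^+_\lambda=\sA_\lambda\otimes\sB_\lambda^*,\qquad
P^-_\lambda=\sB_\lambda\otimes\sA_\lambda^*\simeq P_\lambda^*,\qquad
P^\pm=\bigoplus_{\lambda\subset\rho}P^\pm_\lambda .
\]
The objects $P^\pm_\lambda$ are simple, and we place them in degree $|\lambda|$.

\begin{lemma}\label{schur}
There are morphisms $\phi^+_\lambda\in H(\sA_\lambda,\sB_\lambda)$ and
$\phi^-_\lambda\in H(\sB_\lambda,\sA_\lambda)$ of degree $|\lambda|$, for
$\lambda\subset\rho$, such that
\[
(\phi^\pm)^{\otimes m}=\bigoplus_{\lambda\subset\rho,\ |\lambda|=m}
\mathrm{id}_{U_\lambda}\otimes\phi^\pm_\lambda .
\]
Here $U_\lambda$ is the seminormal $H_m$-module on all standard tableaux of shape
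$\lambda$.
\end{lemma}
\begin{proof}
By Lemma \ref{natural} and Schur's lemma, it suffices to show that the
$U_\lambda$ are the only simple $H_m$-modules which occur as multiplicity spaces
in both $\sA^{\otimes m}$ and $\sB^{\otimes m}$, decomposed in $\CC$.
They do occur in both, since all subpartitions of $\rho$ are admissible.

A common simple module gives a tableau for $\G_{k+1}$ and a tableau for $\G_k$
with the same contents modulo $d$.
Suppose that the two tableaux agree up to a shape inside $\rho$.
Their next boxes have contents in $[-k,\ell]$, an interval of $d$ integers.
So the next boxes coincide.
This box lies in the first $k$ rows because of $\G_k$, and then in the first
$\ell$ columns because of $\G_{k+1}$. The claim follows by induction.
\end{proof}

Define $\chi^\pm_\lambda=\ev\circ(\phi^\pm_\lambda\otimes1)\in H(P^\pm_\lambda,1)$
and $\chi^\pm=\sum_\lambda\chi_\lambda^\pm$.
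The components of $\chi^+$ are left natural, and those of $\chi^-$ are right
natural. Let
\[
\theta:P^+\otimes P^-\longrightarrow\R
\]
be the morphism of degree zero which corresponds to $\chi^+\otimes\chi^-$.
Left naturality gives
\begin{equation}\label{commute}
\chi^+\otimes\chi^-=(\chi^-\otimes\chi^+)\,\Phi(c_{P^+,P^-}).
\end{equation}

\begin{lemma}\label{top}
We have $P^+_\rho\otimes P^-_\rho\simeq1$, and $\theta$ is nonzero on this
summand.
\end{lemma}
\begin{proof}
The objects $\sA_\rho=J_A^k$ and $\sB_\rho=D_B^\ell$ are invertible, which gives
the first claim.
The composite $\phi^+_\rho\phi^-_\rho$ factors through
$\chi^-_\rho\otimes\chi^+_\rho\otimes1$, so it suffices to show that it is
nonzero.
By Lemma \ref{schur}, it is induced by multiplication by $a_1\cdots a_{k\ell}$ on
the summand $(\wedge^kB)^{\otimes\ell}$ of $B^{\otimes k\ell}$.
On this invertible bimodule, the product acts as a root of unity times
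$e_k^\ell$. This is nonzero in the ring (\ref{jacobi}).
\end{proof}

\begin{proposition}\label{pieri}
There are morphisms $\alpha^+:\sA\otimes P^+\to\sB\otimes P^+$ and
$\alpha^-:\sB\otimes P^-\to\sA\otimes P^-$ of degree one in $\K$ with the
following properties.
\begin{itemize}
\item[(1)] $\phi^\pm\otimes\chi^\pm=(1\otimes\chi^\pm)\,\Phi(\alpha^\pm)$.
\item[(2)] As ungraded objects,
\[
\ker\alpha^+\oplus(\psi\otimes\coker\alpha^+)\simeq P^+,\qquad
(\psi\otimes\ker\alpha^-)\oplus\coker\alpha^-\simeq P^- .
\]
\item[(3)] If $Z\subset P^+\otimes Y$ and $(\alpha^+\otimes1)(\sA\otimes Z)=0$,
then $Z\subset P^+_\rho\otimes Y$.
The same holds with $P^-$, $\alpha^-$ and $\sB$ in place of $P^+$, $\alpha^+$ and
$\sA$.
\end{itemize}
\end{proposition}
\begin{proof}
See Section \ref{sec7.3}.
\end{proof}

\subsection{Main theorem}\label{sec6.3}

\begin{theorem}\label{main2}
The morphism $\theta$ is an isomorphism. Hence
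\[
\Hom^j_{\D}(\Phi X,\Phi Y)\simeq
\bigoplus_{\substack{\lambda,\mu\subset\rho\\|\lambda|+|\mu|=j}}
\Hom_{\K}(X,Y\otimes P_\lambda\otimes P_\mu^*).
\]
\end{theorem}
\begin{proof}
By Proposition \ref{pieri} (1), the morphism $\theta$ intertwines
$\alpha^+\otimes1$ with $\phi^+_\R$.
After identifying $P^+\otimes P^-$ with $P^-\otimes P^+$ as in (\ref{commute}),
it also intertwines $\alpha^-\otimes1$ with $\phi^-_\R$.
So the image of $\theta$ is a left $Q$-submodule.
It contains the unit, and therefore contains $Q$.

{\bf Step 1: $\theta$ is injective and its image has a complement.}
By Lemma \ref{top}, there is a homogeneous morphism $\tau:\R\to1$ which is
nonzero on $\theta(P^+_\rho\otimes P^-_\rho)$.
Composing the product $Q\otimes\R\to\R$ with $\tau$ gives a morphism
$\R\to Q^*$. Let $N$ be its kernel.
Then $N$ is a graded left $Q$-submodule on which $\tau$ vanishes.

Suppose that $\theta^{-1}(N)\neq0$, and let $Z$ be its part of highest degree.
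The maps $\alpha^\pm\otimes1$ preserve $\theta^{-1}(N)$ and raise the degree.
So they vanish on $\sA\otimes Z$ and on $\sB\otimes Z$, respectively.
By Proposition \ref{pieri} (3), we get $Z=P^+_\rho\otimes P^-_\rho$.
This contradicts the choice of $\tau$.

We thus have injections $P^+\otimes P^-\to\R/N\to Q^*$.
Since $Q$ lies in the image of $\theta$ and has the same length as $Q^*$, it
follows that
\[
\theta:P^+\otimes P^-\xrightarrow{\ \simeq\ }Q,\qquad\R=Q\oplus N .
\]
The morphisms $\phi^\pm_\R$ respect this decomposition.
It remains to prove that $N=0$.
For an object $X$, put $\widetilde X=X\oplus(\psi\otimes X)$, and call $X$
{\bf good} if $\Hom_\K(\widetilde X,N)=0$.

{\bf Step 2: the unit is good.}
By Section \ref{sec2.1}, the space $\Hom_\K(\widetilde1,\R)$ has dimension
$\binom{k+\ell}{k}$.
Each of the $\binom{k+\ell}{k}$ summands $P^+_\lambda\otimes P^-_\lambda$ of $Q$
contains the unit. Hence $\Hom_\K(\widetilde1,N)=0$.

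{\bf Step 3: if $X$ is good, so are $\sA^*\otimes X$ and $\sB^*\otimes X$.}
For $Z\in\{\R,Q,N\}$, consider the linear maps
\begin{equation}\label{pair}
\Hom_\K(\widetilde X,\sA\otimes Z)
\ \underset{\phi^-}{\overset{\phi^+}{\rightleftarrows}}\
\Hom_\K(\widetilde X,\sB\otimes Z).
\end{equation}
Let $n^\pm(Z)$ be the sum of the dimensions of the kernel and the cokernel of
$\phi^\pm$. Then $n^\pm(\R)=n^\pm(Q)+n^\pm(N)$.

By (\ref{two}), the cone of each $\phi^\pm$ is a shift of $I$.
The long exact sequences and (\ref{represent}) give
\[
n^\pm(\R)=\dim\Hom_\K(\widetilde X,\R).
\]
On the other hand, Proposition \ref{pieri} (2) gives
\[
n^\pm(Q)=\dim\Hom_\K(\widetilde X,Q).
\]
These numbers agree because $X$ is good, so $n^\pm(N)=0$.
Thus both maps in (\ref{pair}) are bijective for $Z=N$.
Their composite is an automorphism of degree $2$ of a finite-dimensional graded
vector space. Hence both spaces are zero, which is the claim.

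In a fusion category, the dual of an object is a summand of a sum of its tensor
powers. So every simple object of $\K$ is a summand of a tensor product of
copies of $\sA^*$, $\sB^*$ and $\psi$.
By Steps 2 and 3 all simple objects are good, and $N=0$.
The formula now follows from (\ref{represent}).
\end{proof}

\begin{corollary}\label{main1}
The functor $\Phi$ is a tensor equivalence from $\K(k,\ell)$ onto the full
subcategory of $\D$ generated by $\overline A$, $\overline B$ and
$I\langle1\rangle$ under tensor products, direct sums and direct summands.
\end{corollary}
\begin{proof}
For $j=0$, only $\lambda=\mu=\emptyset$ contributes to Theorem \ref{main2}, and
the isomorphism is $g\mapsto\Phi(g)$. So $\Phi$ is fully faithful.
The objects $\sA$, $\sB$ and $\psi$ generate $\K$.
\end{proof}

\subsection{Example: Minimal model and twisted theta graph}

For $k=1$, we have
\[
\Sym^mA=\C[x,x']\Big/\prod_{j=0}^m(x'-\eta^jx)\,\{-m\},
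\]
and $B$ is the graph of $x'=\eta x$.
So the simple objects in the image of $\Phi$ are the rank one factorizations with
consecutive roots of unity, as in \cite{DRR,RW}.

For general $k$, let $\mu\subset\rho$ have at most $k-1$ rows, and put
$\lambda=(\ell,\mu_1,\dots,\mu_{k-1})$.
By (\ref{current}), the object $P_\lambda\otimes P_\mu^*$ contains
$J_A\otimes J_B^{-1}\otimes\sB\simeq\psi\otimes\sB$.
Theorem \ref{main2} therefore gives $\binom{d-2}{k-1}$ independent odd morphisms
$\overline B\to I$, of degrees $\ell+2|\mu|$.

This number can be compared with the planar calculus.
Closing the twisted bubble gives a theta graph with colors $1$, $k-1$ and $k$.
The digon isomorphism of \cite[Section 4.4]{Yon} turns it into
$\binom{d-2}{k-1}$ copies of the twisted $1$-colored circle, whose cohomology is
one-dimensional.

\section{Proof of Propositions}\label{sec7}

\subsection{Proof of Proposition \ref{descent}}\label{sec7.1}

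Let $G$ denote either $F$ or $\pi$.
For $i=1,2$, we have isomorphisms $u_i:G(\gamma_i)\to1$ such that
\begin{equation}\label{central}
(1\otimes u_i)\,G(c_{\gamma_i,X})=u_i\otimes1\qquad\text{for all }X .
\end{equation}
For $F$ this follows from the hypothesis.
For $\pi$ any choice works, since $\pi$ is braided.

For $\gamma=\gamma_1^{a}\otimes\gamma_2^{b}$, put
$u_\gamma=u_1^{\otimes a}\otimes u_2^{\otimes b}$.
Negative powers are defined by $u_{\gamma_i^{-1}}\otimes u_i=G(\ev)$.
Each $u_\gamma$ satisfies (\ref{central}). Define
\[
G^\sharp:\bigoplus_{\gamma\in\Gamma}\Hom_\CC(X,\gamma\otimes Y)\to\Hom(GX,GY),
\qquad g\mapsto(u_\gamma\otimes1)\,G(g).
\]

Let $X$ and $Y$ be simple. By Lemma \ref{pi} and rigidity, $\pi X\simeq\pi Y$ if
and only if $X\simeq\gamma\otimes Y$ for some $\gamma\in\Gamma$.
This $\gamma$ is determined by the bidegrees of $X$ and $Y$.
Hence $\pi^\sharp$ is bijective for simple objects, and so for all objects.

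By (\ref{central}), we have
$u_2\otimes u_1=(u_1\otimes u_2)G(c_{\gamma_2,\gamma_1})$.
It follows that
\[
u_\gamma\otimes u_{\gamma'}=u_{\gamma\gamma'}\,G(\sigma),
\]
where $\sigma:\gamma\otimes\gamma'\to\gamma\gamma'$ is composed of braidings and
duality maps and does not depend on $G$.
Using (\ref{central}) once more, we find for $g:X\to\gamma\otimes Y$ that
\begin{align*}
G^\sharp(g')\circ G^\sharp(g)
&=G^\sharp\big((\sigma\otimes1)(1\otimes g')g\big)
&&(g':Y\to\gamma'\otimes Z),\\
G^\sharp(g)\otimes G^\sharp(g')
&=G^\sharp\big((\sigma\otimes1)(1\otimes c_{\gamma',Y}^{-1}\otimes1)(g\otimes g')\big)
&&(g':X'\to\gamma'\otimes Y').
\end{align*}
The arguments of $G^\sharp$ on the right-hand sides do not depend on $G$.
Therefore the assignment $\pi X\mapsto FX$, together with
$F^\sharp(\pi^\sharp)^{-1}$ on morphisms, preserves composition and tensor
products. It sends $\pi(g)$ to $F(g)$, so it preserves the associators.
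Since $\pi$ is essentially surjective, this defines $\Phi$. \qed

\subsection{Proof of Proposition \ref{contractible}}\label{sec7.2}

Put $m=\ell+1=d-k$. We ignore grading shifts.
For $j<d$, write the $j$-th elementary symmetric function as a polynomial in the
first $j$ power sums. Substitute $(p'_i-p_i)/(\eta^i-1)$ for the $i$-th power
sum, and call the result $E_j\in S\otimes S$.
By (\ref{right}), the element $E_j$ acts on $\Sym^mA$ as $e_j(a_1,\dots,a_m)$.
Hence $\Sym^mA$ is a quotient of
\[
C=S\otimes S\,/\,(E_{m+1},\dots,E_{d-1},\,W-W').
\]

We claim that these $k$ relations, together with $e_1,\dots,e_k$, vanish
simultaneously only at the origin.
Take a common zero, and let $\mathbf y$ be the multiset of $k$ numbers with
elementary symmetric functions $e'_j$.
Let $\mathbf a$ be the multiset of $m$ numbers with $e_j(\mathbf a)=E_j$ for
$j\leq m$. This equality also holds for $m<j<d$, where both sides vanish.
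Newton's identities give
\[
p_j(\mathbf y)+p_j(\mathbf a)=p_j(\eta\mathbf a)
\]
for $j<d$. The equation $W=W'$ gives it for $j=d$.
So the two multisets $\mathbf y\cup\mathbf a$ and
$\eta\mathbf a\cup\{0,\dots,0\}$ of size $d$ are equal.
Counting their nonzero elements shows that $\mathbf y$ consists of zeros.
This proves the claim.

These $2k$ homogeneous elements therefore form a regular sequence, in any order.
Hence $C$ is a free left $S$-module of rank
\[
\frac{(m+1)(m+2)\cdots d}{k!}=\binom{d}{k}.
\]
By (\ref{rank}) this is the rank of $\Sym^mA$, so $C=\Sym^mA$.
Moreover, $C$ is the quotient of $S\otimes S/(W-W')$ by a regular sequence, and
thus has finite projective dimension over that ring.
Proposition \ref{bimod} (3) gives the first statement.

If $k\geq2$, then $\ell+2<d$, and $\Sym^{\ell+2}A$ is a summand of
$\Sym^{\ell+1}A\otimes A$.
So the first two terms in Proposition \ref{symmetric} for $m=\ell+2$ give
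contractible factorizations. Hence so does the third. \qed

\subsection{Proof of Proposition \ref{pieri}}\label{sec7.3}

We write $\lambda\to\nu$ if $\lambda\subset\nu\subset\rho$ and $\nu$ has one more
box than $\lambda$.
By Lemma \ref{schur} and the branching rule for the modules $U_\nu$, we have
\[
\phi^+\otimes\phi^+_\lambda
=\sum_{\lambda\to\nu}\Phi(i_{\lambda\nu})\,\phi^+_\nu\,\Phi(r_{\lambda\nu}),
\]
where $r_{\lambda\nu}:\sA\otimes\sA_\lambda\to\sA_\nu$ and
$i_{\lambda\nu}:\sB_\nu\to\sB\otimes\sB_\lambda$ are a projection and an
inclusion of the Pieri decompositions.
Let $i^\vee_{\lambda\nu}:\sB^*_\lambda\to\sB_\nu^*\otimes\sB$ be the mate of
$i_{\lambda\nu}$. Then
\[
\phi^+\otimes\chi^+_\lambda
=\sum_{\lambda\to\nu}(\chi^+_\nu\otimes1)\,
\Phi(r_{\lambda\nu}\otimes i^\vee_{\lambda\nu}).
\]
Since $\chi^+_\nu$ is left natural, property (1) holds with
\[
\alpha^+=\sum_{\lambda\to\nu}
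c_{P^+_\nu,\sB}\,(r_{\lambda\nu}\otimes i^\vee_{\lambda\nu}).
\]

For each pair $\lambda\to\nu$, this morphism maps the summand
$\sA_\nu\otimes\sB^*_\lambda$ of $\sA\otimes P^+_\lambda$ isomorphically onto the
summand $\sA_\nu\otimes\sB^*_\lambda$ of $\sB\otimes P^+_\nu$.
It has no other components.
The kernel and the cokernel consist of the remaining summands in the Pieri rule.
We rewrite them by (\ref{current}) and Lemma \ref{pi}, with all sums taken over
partitions inside $\rho$:
\begin{align*}
\ker\alpha^+
&=\bigoplus_{\lambda_k\geq1}\sA_{\lambda+\epsilon_{k+1}}\otimes\sB^*_\lambda
\simeq\bigoplus_{\lambda_k\geq1}P^+_{\lambda-(1^k)},\\
\coker\alpha^+
&=\bigoplus_{\nu_k=0}\sA_\nu\otimes\sB^*_{\nu-\epsilon_k}
\simeq\bigoplus_{\nu_k=0}\psi\otimes P^+_{(\ell,\nu_1,\dots,\nu_{k-1})}.
\end{align*}
The first line lists the partitions whose first row is shorter than $\ell$.
The second lists those whose first row has length $\ell$.
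This proves (2) for $\alpha^+$.

We define $\alpha^-$ in the same way, with $\sA$ and $\sB$ exchanged.
Since $\chi^-_\nu$ is right natural, the crossing to be used is
$c^{-1}_{\sA,P^-_\nu}$. Now the remaining summands are
\begin{align*}
\ker\alpha^-
&=\bigoplus_{\lambda_1=\ell}\sB_{\lambda+\epsilon_1}\otimes\sA^*_\lambda
\simeq\bigoplus_{\lambda_1=\ell}\psi\otimes P^-_{(\lambda_2,\dots,\lambda_k,0)},\\
\coker\alpha^-
&=\bigoplus_{\nu_1<\ell}\sB_\nu\otimes\sA^*_{\nu-\epsilon_{k+1}}
\simeq\bigoplus_{\nu_1<\ell}P^-_{\nu+(1^k)}.
\end{align*}
These lines list the partitions with fewer than $k$ rows and with exactly $k$
rows. This proves (2) for $\alpha^-$.

Finally, let $Z$ be as in (3), and let $z_\lambda:Z\to P^+_\lambda\otimes Y$ be
the components of the inclusion.
If $\lambda\neq\rho$, choose $\nu$ with $\lambda\to\nu$.
By the description of $\alpha^+$, the composite
\[
\sA\otimes Z\xrightarrow{\ 1\otimes z_\lambda\ }\sA\otimes P^+_\lambda\otimes Y
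\xrightarrow{\ r_{\lambda\nu}\otimes1\ }\sA_\nu\otimes\sB_\lambda^*\otimes Y
\]
is zero.
The mate $P^+_\lambda\to\sA^*\otimes\sA_\nu\otimes\sB^*_\lambda$ of
$r_{\lambda\nu}\otimes1$ is nonzero. It is injective because $P^+_\lambda$ is
simple. By adjunction, we get $z_\lambda=0$.
The same argument applies to $\alpha^-$. \qed

\end{document}
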